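# Higher connected covers as Banach–Lie groups and the homotopy theory of unitary groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Higher connected covers of Lie groups, such as the string group, are usually modelled by higher categorical objects or by Fréchet–Lie groups. We show that for the classical compact groups, and for the unitary groups of all complex C\*-algebras, they exist as extensions of Banach–Lie groups. More generally, every map from a connected CW complex to the classifying space of a unitary group is induced by a morphism of C\*-algebras. Consequently, unitary groups with the norm topology model the entire homotopy category of topological groups.

The proof enlarges an open set to an open orbit without changing its homotopy type. A variant shows that properly infinite C\*-algebras need not be $K_1$-injective, and that every conical monoid is the Murray–von Neumann monoid of a C\*-algebra. This settles a question of Blanchard, Rohde and Rørdam and a conjecture of Ara and Goodearl.

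**MSC:** 22E65, 46L05, 46L80, 55R35

**Keywords:** Banach–Lie group; string group; classifying space; unitary group; nonstable K-theory

## Introduction

Finite-dimensional Lie groups are subject to strong homotopical restrictions. One of them, the vanishing of $\pi_2$, underlies Cartan's approach to Lie's Third Theorem. It is lost for Banach–Lie groups, and so is the theorem [EK64, Nee02]. Wockel [Woc11] recovered the theorem by passing to étale Lie 2-groups (see also [WZ16]). His construction amounts to replacing a Lie group by a 2-connected cover which is no longer a group.

One degree higher the same difficulty produces the string group, the 3-connected cover of $\operatorname{Spin}(n)$. It has models as a topological group [Sto96] and as a Lie 2-group [BCSS07, Hen08, SP11, LW24]. Nikolaus, Sachse and Wockel [NSW13] found a model as a Fréchet–Lie group, consisting of bundle automorphisms that cover translations. This model does not pass to Banach completions of finite differentiability, because infinitesimal translations lose derivatives.

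It is therefore natural to ask how much homotopy theory can be carried out with Banach–Lie groups and honest homomorphisms. The main source of such groups is the unitary group $U(D)$ of a C\*-algebra $D$. Its homotopy type has been studied for many classes of algebras (cf. [Kui65, Min87, Tho91, Sch98, KSS08]), and examples with interesting groups of components go back to [Yue73, Pau82]. Our main result says that there are no restrictions, either on the objects or on the morphisms.

**Theorem.** *Let $B$ be a complex C\*-algebra, $X$ a pointed connected CW complex and $h\colon X\to\mathbf BU(B)$ a pointed map. Then there is a morphism of C\*-algebras $\Phi\colon D\to B$ and a weak equivalence $X\simeq\mathbf BU(D)$ under which $h$ is induced by $\Phi$. After inverting the morphisms which it sends to weak equivalences, the functor $D\mapsto\mathbf BU(D)$ becomes an equivalence from C\*-algebras to the homotopy category of pointed connected CW complexes.*

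In particular, every topological group is equivalent as a loop space to a Banach–Lie group, and every group is the group of components of a unitary group.

The proof occupies the first three sections. In Section 1 we describe open sets as non-vanishing loci of convex families of Hermitian forms. We show that freely extending a contraction does not change the homotopy type of such a locus. In Section 2 we repeat this until the locus is a union of open orbits. In Section 3 we obtain $U(D)$ from the stabiliser of a point. The argument also applies to real and quaternionic matrix algebras $B$, and Section 4 draws the following consequence.

**Theorem.** *Let $G$ be $\operatorname{Spin}(n)$, $\operatorname{SU}(n)$, $\operatorname{Sp}(n)$, or a connected covering of the identity component of the unitary group of a complex C\*-algebra. For every $k\ge1$ there is an extension of Banach–Lie groups $K\to G\langle k\rangle\to G$ which is a $k$-connected cover. In particular, the string and fivebrane groups exist as Banach–Lie extensions of $\operatorname{Spin}(n)$.*

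In Section 5 we extend unitaries instead of contractions. The homotopy type then changes, but in a controlled way. This decides two problems on components of unitary groups and of Grassmannians, which were posed in [BRR08] and [AG11] and to our knowledge have remained open.

**Theorem.** *The properly infinite full unital free product $\mathcal O_2*C(S^1)$ is not $K_1$-injective. For every finitely separated graph the natural map $\mathcal M(E,\mathcal C)\to V(C^*(E,\mathcal C))$ is an isomorphism. In particular, every conical commutative monoid is the Murray–von Neumann monoid of a C\*-algebra.*

Several ingredients are borrowed. Certifying a quadratic implication by convex separation is the S-procedure of control theory [PT07]. Convex families of forms are used for topological purposes in [Agr90]. Stepwise extension of positive forms is familiar from positive definite functions on free groups [BT07]. The statement on monoids is the C\*-analogue of Bergman's theorem for rings [Ber74].

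We do not obtain covers of arbitrary Banach–Lie groups, nor string extensions of $F_4,E_6,E_7,E_8$. These questions are discussed in Section 6. An appendix collects background material.

## Conventions

The ground field $\mathbb K$ is $\mathbb R$ or $\mathbb C$. A *form* is a positive semidefinite Hermitian form, and we write $q(m):=q(m,m)$. Sets of forms carry the topology of pointwise convergence.

C\*-algebras need not be unital. A real C\*-algebra is a closed \*-algebra of operators on a real Hilbert space, and its states are required to satisfy $\varphi(x^*)=\varphi(x)$. We write $A^\times$ for the units of a unital algebra. For a C\*-algebra $D$, let $GL(D)$ and $U(D)$ be the groups of invertible and of unitary elements in $1+D\subseteq D^+$, where $D^+$ is obtained by adjoining a unit. For unital $D$ these are isomorphic to the usual groups. Both are Banach–Lie groups in the norm topology, and polar decomposition deformation retracts $GL(D)$ onto $U(D)$. Extensions of Lie groups are required to have smooth local sections.

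Weak equivalence means weak homotopy equivalence, and $\mathbf BG$ is the classifying space of $G$. The base of a pointed principal $G$-bundle with weakly contractible total space is canonically isomorphic to $\mathbf BG$ in the pointed weak homotopy category. This identification is natural for pointed bundle maps that are equivariant along a homomorphism.

## 1. Quadratic spaces

This section contains the extension step on which the realisation theorem rests.

**Definition 1.1.** A *quadratic space* is a vector space $M$ together with a non-empty compact convex set $\mathcal Q$ of forms on $M$. We put
$$\|m\|:=\max_{q\in\mathcal Q}q(m)^{1/2},\qquad \delta(m):=\min_{q\in\mathcal Q}q(m)^{1/2},\qquad Y(M):=\{m:\delta(m)>0\}.$$
An *enlargement* of $(M,\mathcal Q)$ is a quadratic space $(M',\mathcal Q')$ with $M\subseteq M'$ such that restriction maps $\mathcal Q'$ onto $\mathcal Q$.

We topologise $M$ by the seminorm $\|\cdot\|$. Since $\delta$ is 1-Lipschitz, $Y(M)$ is open. An enlargement does not change $\|\cdot\|$ or $\delta$ on $M$, so $Y(M')\cap M=Y(M)$. We equip the union of a well-ordered chain of enlargements with all forms whose restrictions lie in the given sets. By compactness, it is an enlargement of each member of the chain.

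**Definition 1.2.** A *partial contraction* on $M$ is a pair of linear maps $a\colon N\to M$ and $a^*\colon N_*\to M$, defined on subspaces of $M$, such that
$$q(an)\le q(n),\qquad q(a^*k)\le q(k),\qquad q(an,k)=q(n,a^*k)$$
for all $q\in\mathcal Q$, $n\in N$ and $k\in N_*$.

The notion is symmetric in $a$ and $a^*$, and a partial contraction remains one in every enlargement. We now extend $a$ freely to all of $M$. Set
$$M':=(M\oplus M)/\{(an,-n):n\in N\}$$
and denote classes by $[m,m']$. We embed $M$ by $m\mapsto[m,0]$. The map $\tilde a\colon M\to M'$, $\tilde am:=[0,m]$, extends $a$. Let $\mathcal Q'$ consist of the forms $q'$ on $M'$ satisfying
$$q'|_M\in\mathcal Q,\qquad q'(\tilde am)\le q'(m),\qquad q'(\tilde am,k)=q'(m,a^*k)\qquad(m\in M,\ k\in N_*).$$
This set is convex, closed and pointwise bounded, hence compact.

**Proposition 1.3.** *$(M',\mathcal Q')$ is an enlargement of $(M,\mathcal Q)$ on which $(\tilde a,a^*)$ is a partial contraction. The inclusion $Y(M)\to Y(M')$ is a weak equivalence.*

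**Proof.** For $q\in\mathcal Q$, $m,m'\in M$ and $k\in N_*$ put
$$F_q(m,m',k):=q(m)-q(m')+2\operatorname{Re}\big(q(m,k)+q(m',a^*k)\big).$$
The last term does not change if $(m,m')$ is replaced by $(m-an,m'+n)$. We claim that $q$ has an extension $q'\in\mathcal Q'$ with $q'([m,m'])=0$ if and only if
$$F_q(m-an,m'+n,k)\le0\qquad\text{for all }n\in N,\ k\in N_*.\tag{1}$$

If $q'$ exists, then $q(m)=q'(\tilde am')\le q(m')$ and $q(m,k)=-q'(\tilde am',k)=-q(m',a^*k)$. Thus $F_q(m,m',k)\le0$. The same applies to every representative of $[m,m']$, which gives (1).

Conversely, since $k$ runs through a subspace, (1) says that
$$q(m-an)\le q(m'+n)\quad\text{and}\quad q(m,k)+q(m',a^*k)=0$$
for all $n$ and $k$. Let $\mathcal H$ be the Hilbert space obtained from $(M,q)$ by separation and completion. Then
$$T_0(n+\lambda m'):=an-\lambda m,\qquad S_0k:=a^*k$$
are well-defined contractions on subspaces of $\mathcal H$, and $\langle T_0x,k\rangle=\langle x,S_0k\rangle$. By Parrott's Theorem A.3 there is a contraction $T$ on $\mathcal H$ which extends $T_0$ and whose adjoint extends $S_0$. The form $q'([m_1,m_2]):=\|m_1+Tm_2\|_{\mathcal H}^2$ has the required properties. This proves the claim. The case $m=m'=0$ shows that $M'$ is an enlargement.

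Now consider the open set
$$Z:=\{(m,m',k)\in M\oplus M\oplus N_*: F_q(m,m',k)>0\text{ for all }q\in\mathcal Q\}$$
and the continuous linear surjection $p(m,m',k):=[m,m']$. By the claim, $p(Z)\subseteq Y(M')$. The left side of (1) is affine and continuous in $q$. It is concave in $(n,k)$, because its quadratic part is $q(an)-q(n)$. If $[m,m']\in Y(M')$, then (1) fails for each $q$, and by Lemma A.2 a single pair $(n,k)$ violates it for all $q$. Hence $p(Z)=Y(M')$. Concavity also shows that the fibres of $p|_Z$ are convex. By Lemma A.1, $p\colon Z\to Y(M')$ is a weak equivalence.

On the other hand, completing squares gives
$$F_q(m,m',k)=q(m+k)-q(m'-a^*k)-\big(q(k)-q(a^*k)\big).$$
The two subtracted terms are non-negative quadratic forms. Therefore $(m,m',k)\mapsto m+k$ maps $Z$ onto $Y(M)$ with convex fibres, and it is a weak equivalence too. So is its section $y\mapsto(y,0,0)$. The composite of this section with $p$ is the inclusion $Y(M)\to Y(M')$. ∎

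## 2. Homogeneous enlargements

We now adjoin enough operators to make $Y(M)$ locally homogeneous. Since we want to realise maps, we do this over a fixed target.

Let $R$ be a unital C\*-algebra and $L\ne R$ a closed left ideal. Let $S_L$ be the set of states that vanish on the positive elements of $L$. Each $\varphi\in S_L$ defines a form $x+L\mapsto\varphi(x^*x)$ on $R/L$. We denote the set of these forms by $\mathcal Q_L$. The following facts are standard.

**Lemma 2.1.** *$(R/L,\mathcal Q_L)$ is a quadratic space whose seminorm is the quotient norm. If $v,y\in R/L$ satisfy $q(v)<q(y)$ for all $q\in\mathcal Q_L$, then $v=by$ for a contraction $b\in R$.*

**Proof.** Let $s=s^*\in R$ satisfy $\varphi(s)>0$ for all $\varphi\in S_L$. The compact sets of states $\{\varphi:\varphi(s+l)\le0\}$, for positive $l\in L$, are directed downwards and have empty intersection. So one of them is empty, that is, $s+l$ is positive and invertible for some positive $l\in L$. If $S_L$ were empty, then taking $s=0$ would give $L=R$. Thus $\mathcal Q_L$ is non-empty, and it is clearly compact and convex.

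The seminorm is at most the quotient norm. If $\varphi(x^*x)<r^2$ on $S_L$, then $x^*x\le r^2+l$ for some positive $l\in L$. The element $rx(r^2+l)^{-1/2}$ lies in $x+L$ and has norm at most $r$. Hence the two agree.

Finally, lift $v$ and $y$ to $R$ and take $s=y^*y-v^*v$. We obtain an invertible element $t=y^*y+l\ge v^*v$. Then $b:=vt^{-1}y^*$ satisfies $by=v-vt^{-1}l\in v+L$ and $bb^*\le vt^{-1}v^*\le1$. ∎

A linear map $f\colon M\to R/L$ on a quadratic space is called *admissible* if it pulls every form in $\mathcal Q_L$ back to a form in $\mathcal Q$. Such a map is contractive.

For a set $I$, let $A_I$ be the universal unital C\*-algebra generated by contractions $a_i$, $i\in I$. The endomorphisms $a_i\mapsto\tau a_i$, $\tau\in[0,1]$, deformation retract $A_I^\times$ onto $\mathbb K^\times$.

**Proposition 2.2.** *Let $f_0\colon M_0\to R/L$ be admissible. Then there are an algebra $A=A_I$, a Banach $A$-module $\overline M$, an open $A^\times$-invariant set $Y\subseteq\overline M\setminus\{0\}$, a unital morphism $\Phi\colon A\to R$ and continuous linear maps $\iota\colon M_0\to\overline M$ and $f\colon\overline M\to R/L$ such that*

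i) *$\iota$ restricts to a weak equivalence $Y(M_0)\to Y$,*

ii) *$Ay=\overline M$ for all $y\in Y$,*

iii) *$f\circ\iota=f_0$ and $f(xm)=\Phi(x)f(m)$ for $x\in A$ and $m\in\overline M$.*

**Proof.** A *stage* consists of the following data:

- an enlargement $M$ of $M_0$ such that $Y(M_0)\to Y(M)$ is a weak equivalence;
- an admissible extension $f\colon M\to R/L$ of $f_0$;
- a family of partial contractions $(a_i,a_i^*)$ on $M$ and contractions $b_i\in R$, with $fa_i=b_if$ and $fa_i^*=b_i^*f$ on the respective domains.

By Lemma A.1, the union of a well-ordered chain of stages is a stage. There are two further ways to produce stages.

(a) Let $y,v\in M$ satisfy $\|v\|<\delta(y)$. We may add the partial contraction with $N=\mathbb Ky$, $ay=v$ and $N_*=0$. Lemma 2.1 provides a contraction $b$ with $bf(y)=f(v)$.

(b) We may extend one of the $a_i$ by Proposition 1.3, putting $f([m,m']):=f(m)+b_if(m')$. This is well defined. It is admissible because, for each form in $\mathcal Q_L$, the element $b_i$ acts as a contraction with adjoint $b_i^*$. In the same way we may extend $a_i^*$.

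Start from $M_0$ with the empty family. Given $M_n$, perform (a) for all pairs $(y,v)$ in $M_n$ to which it applies. Then perform (b) once for each $a_i$ and each $a_i^*$ along a well-ordering, taking unions at limits. Call the result $M_{n+1}$. On $M_\infty:=\bigcup_n M_n$ all $a_i$ and $a_i^*$ are everywhere defined, and
$$\|v\|<\delta(y)\quad\Longrightarrow\quad v=a_iy\ \text{ for some }i.\tag{2}$$

Let $I$ be the resulting index set, $\overline M$ the Hausdorff completion of $M_\infty$ and $Y:=\{\delta>0\}\subseteq\overline M$. Lemma A.1, applied to the quotient by the null space and then to the completion, gives i).

For each form $q$ of $M_\infty$, the $a_i$ define a \*-representation of $A=A_I$ on the associated Hilbert space. Thus $q(xm)\le\|x\|^2q(m)$ for every \*-polynomial $x$. It follows that $\overline M$ is a Banach $A$-module with $\delta(xm)\le\|x\|\delta(m)$. In particular, $Y$ is $A^\times$-invariant. Setting $\Phi(a_i):=b_i$ and extending $f$ by continuity gives iii).

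Let $y\in Y$. Approximating $y$ by elements of $M_\infty$ and using (2), we see that the closure of $\{xy:\|x\|\le1\}$ contains the ball of radius $\delta(y)/2$ about $0$. Successive approximation, as in the proof of the Open Mapping Theorem, yields $Ay=\overline M$. ∎

## 3. Realising maps of classifying spaces

It remains to find the right quadratic space to start with and to identify the stabilisers.

**Lemma 3.1.** *Let $X$ be a non-empty simplicial complex and $h\colon X\to Y(R/L)$ a continuous map. Then there are a quadratic space $M_0$, an admissible map $f_0\colon M_0\to R/L$ and a continuous map $j\colon X\to Y(M_0)$ such that $f_0\circ j=h$ and*
$$\mathbb K^\times\times X\to Y(M_0),\qquad(\lambda,p)\mapsto\lambda j(p)$$
*is a weak equivalence.*

**Proof.** After subdividing $X$ [Mun84, Thm. 16.4], we may assume that $h$ maps the open star of each vertex $x$ into an open ball $W_x\subseteq Y(R/L)$. Let $T$ be the space of finitely supported $\mathbb K$-valued functions on the vertices, with the Euclidean norm. Put $\sigma(t):=\{x:\operatorname{Re}t_x\ge1\}$ and
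$$\Theta:=\{t\in T:\sigma(t)\text{ is a simplex and }\operatorname{Re}t_x>1\text{ for some }x\},$$
$$\Omega:=\{(t,m)\in\Theta\times R/L: m\in W_x\text{ for all }x\in\sigma(t)\}.$$
Both sets are open, since $\sigma(t')\subseteq\sigma(t)$ for $t'$ near $t$. Using barycentric coordinates, define
$$j_0\colon X\to\Omega,\qquad j_0(p):=\big((2p_x/\max\nolimits_yp_y)_x,\ h(p)\big).$$

For a finite non-empty set $\sigma$ of vertices, let $\Omega_\sigma\subseteq\Omega$ be given by $\operatorname{Re}t_x>1$ for all $x\in\sigma$. It is empty unless $\sigma$ is a simplex. In that case, scaling the coordinates $t_x$ with $x\notin\sigma$ to zero deforms $\Omega_\sigma$ into a non-empty convex set. Moreover, $j_0^{-1}(\Omega_\sigma)$ contracts linearly to the barycentre of $\sigma$. Thus $j_0$ is a weak equivalence over all finite intersections of members of an open cover. It is therefore a weak equivalence [tD08, Thm. 6.7.11].

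Set $M_0:=\mathbb K\oplus T\oplus R/L$, with coordinates $(c,t,m)$. Put $f_0(c,t,m):=m$ and $j:=(1,j_0)$. Let $\mathcal Q_0$ be the closed convex hull of the following pointwise bounded family of forms:

(a) $|c|^2$, and $q(m)$ for $q\in\mathcal Q_L$;

(b) $\|t-ct^0\|^2/(1+\|t^0\|^2)$ for $t^0\in T\setminus\Theta$;

(c) $\dfrac{|t_x-cs|^2}{1+|s|^2}+\dfrac{|\ell(m)-cr|^2}{1+|r|^2}$, where $x$ is a vertex, $\operatorname{Re}s\ge1$, $\ell$ is a functional of norm one on $R/L$, and $r\in\mathbb K\setminus\ell(W_x)$.

Then $f_0$ is admissible, and $\delta^2$ is the infimum of the listed forms. We claim that $Y(M_0)=\mathbb K^\times\cdot(\{1\}\times\Omega)$. Because of the form $|c|^2$, it suffices to consider points $(1,t,m)$.

If $t\notin\Theta$, a form of type (b) vanishes there. If $m\notin W_x$ for some $x\in\sigma(t)$, the Hahn–Banach Theorem provides a form of type (c) that vanishes there.

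Now let $(t,m)\in\Omega$. The forms (a) are bounded away from zero since $m\in Y(R/L)$, and the forms (b) since $\Theta$ is open. In (c), the first summand is bounded away from zero for $x\notin\sigma(t)$, because these $t_x$ take finitely many values, all with real part less than $1$. For the finitely many $x\in\sigma(t)$ the second summand is bounded away from zero, because $|\ell(m)|\le\|m\|$ and $|\ell(m)-r|$ is at least the distance from $m$ to the complement of $W_x$. This proves the claim.

For the direct sum norm on $M_0$, the set $Y(M_0)$ is thus homeomorphic to $\mathbb K^\times\times\Omega$. Passing to the weaker seminorm of $\mathcal Q_0$ is a weak equivalence by Lemma A.1 ii). ∎

**Lemma 3.2.** *Let $A$ be a unital C\*-algebra and $y$ an element of a non-zero Banach $A$-module $\overline M$ with $Ay=\overline M$. Put*
$$J:=\{x\in A:xy=0\},\qquad D:=J\cap J^*,\qquad H:=A^\times\cap(1+J).$$
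*Then $A^\times y$ is open, $A^\times\to A^\times y$ is a principal $H$-bundle, and $U(D)\to H$ is a weak equivalence.*

**Proof.** A continuous linear surjection of Banach spaces has a continuous section [BG52]. Choose one for $x\mapsto xy$ that sends $y$ to $1$. Near $y$ it has invertible values. Since $H$ is the stabiliser of $y$, the first two assertions follow by translation.

For the last one it suffices to treat $GL(D)\to H$. Let $(e_\lambda)$ be an approximate unit of positive contractions in the C\*-algebra $D$. For $x\in J$ we have $x^*x\in D$. Hence $xe_\lambda\to x$, uniformly on compact subsets of $J$.

Let $1+x$ be a map from a disc into $H$ whose boundary values lie in $GL(D)$. For a sufficiently late $e=e_\lambda$ and $e_\tau:=1-\tau+\tau e$, the element $1+xe_\tau$ is invertible on the whole disc for all $\tau\in[0,1]$. Hence so is $1+e_\tau x$. The latter is a homotopy in $H$ which keeps the boundary in $GL(D)$. It ends in $GL(D)$, since both $ex$ and $x^*e$ lie in $J$. ∎

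**Theorem 3.3.** *Let $B$ be a complex C\*-algebra or one of the real C\*-algebras $M_n(\mathbb R)$, $M_n(\mathbb H)$. Let $X$ be a pointed connected CW complex and $h\colon X\to\mathbf BU(B)$ a pointed map. Then there are a C\*-algebra $D$ over the same field, a morphism $\Phi\colon D\to B$ and a pointed weak equivalence $X\to\mathbf BU(D)$ whose composite with $\mathbf BU(\Phi)$ is pointed homotopic to $h$.*

**Proof.** We first choose $R$ and $L$ such that $R^\times$ is contractible and $L\cap L^*\cong B$. In the complex case, let $R$ be the multiplier algebra of $\mathcal K\otimes B^+$, where $\mathcal K$ denotes the compact operators on $\ell^2$. Its unit group is contractible by Mingo's theorem [Min87]. It contains $B\cong e_{11}\otimes B$ as a hereditary subalgebra, and we take $L=\overline{RB}$. In the other cases, let $R$ be the algebra of bounded operators on the real or quaternionic $\ell^2$. Its unit group is contractible by Kuiper's theorem [Kui65]. Here we take $L=Rp$ for a projection $p$ of rank $n$.

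By Lemma 3.2, the orbit $O:=R^\times\cdot(1+L)\subseteq Y(R/L)$ is a classifying space for $R^\times\cap(1+L)$, and hence for $U(B)$. We may thus assume that $X$ is a simplicial complex with base point $x_0$ and that $h\colon X\to O$ satisfies $h(x_0)=1+L$.

Apply Lemma 3.1 and then Proposition 2.2. We obtain $j\colon X\to Y$ with $f\circ j=h$ such that $\mathbb K^\times\times X\to Y$ is a weak equivalence. The orbits of $A^\times$ in $Y$ are open and $\mathbb K^\times$-invariant. As $X$ is connected, $Y$ is a single orbit. Let $J$, $D$ and $H$ be associated with $y_0:=j(x_0)$ as in Lemma 3.2, and consider the principal $H$-bundle
$$E:=\{(p,g)\in X\times A^\times: gy_0=j(p)\}\longrightarrow X.$$

The map $\mathbb K^\times\times E\to A^\times$, $(\lambda,p,g)\mapsto\lambda g$, is the pullback of $\mathbb K^\times\times X\to Y$ along the fibration $A^\times\to Y$. It is therefore a weak equivalence. Its restriction to $\mathbb K^\times\times\{(x_0,1)\}$ is the homotopy equivalence $\mathbb K^\times\to A^\times$. Consequently $E$ is weakly contractible, and
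$$X\simeq\mathbf BH\simeq\mathbf BU(D).$$

Since $f(y_0)=1+L$, we have $\Phi(J)\subseteq L$ and so $\Phi(D)\subseteq B$. The map $E\to R^\times$, $(p,g)\mapsto\Phi(g)$, is pointed and equivariant along $\Phi$. It covers $h$, because $\Phi(g)(1+L)=f(gy_0)=h(p)$. Thus $h$ corresponds to $\mathbf BU(\Phi)$. ∎

**Corollary 3.4.** *For every topological group $G$ there is a complex C\*-algebra $D$ such that $\mathbf BG$ and $\mathbf BU(D)$ are weakly equivalent. Every group is isomorphic to $\pi_0(U(A))$ for a unital complex C\*-algebra $A$.*

**Proof.** Take $B=0$ and let $X$ be a CW approximation of $\mathbf BG$. For the second assertion let $G$ be discrete and use $U(D^+)\cong U(1)\times U(D)$. ∎

Let $\mathcal W$ be the class of morphisms of complex C\*-algebras that induce weak equivalences of unitary groups.

**Theorem 3.5.** *The functor $D\mapsto\mathbf BU(D)$ induces an equivalence from the localisation of the category of complex C\*-algebras at $\mathcal W$ to the homotopy category of pointed connected CW complexes.*

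**Proof.** Essential surjectivity is the case $B=0$ of Theorem 3.3. For fullness, let $h\colon\mathbf BU(D)\to\mathbf BU(B)$ be given. Apply the theorem to
$$(\operatorname{id},h)\colon\mathbf BU(D)\to\mathbf BU(D)\times\mathbf BU(B)\simeq\mathbf BU(D\oplus B).$$
This gives $(w,\Phi)\colon D'\to D\oplus B$ such that $w\in\mathcal W$ and $\Phi w^{-1}$ induces $h$.

For faithfulness, note first that homotopic morphisms agree in the localisation, since the inclusion of the constants $B\to C([0,1],B)$ is in $\mathcal W$. For $\Phi_i\colon D_i\to B$, consider the algebra of triples $(d_1,\gamma,d_2)$, where $\gamma$ is a path from $\Phi_1(d_1)$ to $\Phi_2(d_2)$. Its unitary group is the homotopy pullback of the unitary groups, so its projection to $D_1$ is in $\mathcal W$ if $\Phi_2$ is. It follows that each morphism of the localisation is a fraction $\Phi w^{-1}$, and that any two parallel morphisms have a common denominator.

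It thus suffices to consider $\Phi_1,\Phi_2\colon D\to B$ which induce pointed homotopic maps of classifying spaces. Let $D'$ be the algebra of pairs $(d,\gamma)$, where $\gamma$ is a path from $\Phi_1(d)$ to $\Phi_2(d)$. By the long exact homotopy sequences, $\mathbf BU(D')$ is weakly equivalent to the base component of the homotopy equaliser of the two induced maps. The given homotopy therefore provides a homotopy section of $\mathbf BU(D')\to\mathbf BU(D)$. By Theorem 3.3 this section is induced by some $D''\to D'$. The composite $w\colon D''\to D$ is in $\mathcal W$, and $\Phi_1w$ is homotopic to $\Phi_2w$. Hence $\Phi_1=\Phi_2$ in the localisation. ∎

## 4. Higher connected covers

A homomorphism $G'\to G$ is a *$k$-connected cover* if $G'$ is $k$-connected and $\pi_i(G')\to\pi_i(G)$ is an isomorphism for $i>k$.

**Theorem 4.1.** *Let $B$ be as in Theorem 3.3 and let $G$ be a connected covering group of the identity component of $U(B)$, or let $G=\operatorname{SU}(n)$. For every $k\ge1$ there is an extension of Banach–Lie groups*
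$$K\to G\langle k\rangle\to G$$
*which is a $k$-connected cover. Moreover, $G\langle k\rangle$ is the unitary group of a real or complex C\*-algebra.*

**Proof.** Apply Theorem 3.3 to the $(k+1)$-connected cover of $\mathbf BU(B)$. We obtain $\Phi\colon D\to B$ such that $U(\Phi)$ is a $k$-connected cover. Put
$$D':=\{(d,\gamma)\in D\oplus C([0,1],B):\gamma(0)=\Phi(d)\},\qquad\Phi'(d,\gamma):=\gamma(1).$$
Contracting paths deforms $U(D')$ onto $U(D)$, so $U(\Phi')$ is a $k$-connected cover as well. The map $s(b):=(0,\tau\mapsto\tau b)$ is a bounded linear \*-preserving section of $\Phi'$. Hence $\exp\circ s\circ\log$ is a smooth local section of $U(\Phi')$. Thus $U(D')$ is an extension of the identity component of $U(B)$ by $U(\ker\Phi')$.

Since $U(D')$ is 1-connected, this homomorphism lifts to every connected covering group. The lift has smooth local sections, and is therefore surjective and an extension. For $\operatorname{SU}(n)$, use the covering $\operatorname{SU}(n)\times\mathbb R$ of $U(n)$ and project to the first factor. ∎

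**Example 4.2.** The algebras $M_n(\mathbb R)$ and $M_n(\mathbb H)$ yield all higher connected covers of $\operatorname{Spin}(n)$ and $\operatorname{Sp}(n)$. For $k=3$ and $n\ge5$ we obtain an extension of Banach–Lie groups
$$K\to\operatorname{String}(n)\to\operatorname{Spin}(n)$$
in which $K$ is a $K(\mathbb Z,2)$. It is a smooth string group model in the sense of [NSW13]. The case $k=7$ gives the fivebrane group. Since $\operatorname{Spin}(7)/G_2\cong S^7$, the inclusion of $G_2$ is an isomorphism on $\pi_3$. Pulling back $\operatorname{String}(7)$ therefore gives a Banach–Lie string extension of $G_2$.

**Remark 4.3.** For $k=2$ and simply connected $G$, Theorem 4.1 provides an ordinary Lie group where [Woc11, Sect. 5] uses an étale Lie 2-group. The 2-group keeps the Lie algebra of $G$ and gives up strict associativity. The group $G\langle2\rangle$ keeps associativity and extends the Lie algebra by a Banach–Lie ideal. Being 1-connected, each $G\langle k\rangle$ is determined by its Lie algebra, so the whole cover is encoded in an extension of ordinary Banach–Lie algebras.

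## 5. Components of unitary groups and Grassmannians

In this section $\mathbb K=\mathbb C$. We extend unitaries between direct sums, one vector at a time, and follow the components of the non-vanishing loci.

Fix a set of *sorts*. We consider spaces $M=\bigoplus_sM_s$ graded by the sorts, and only those forms for which the summands are orthogonal. For a finite list $P=(s_1,\dots,s_k)$ of sorts put $M^P:=\prod_iM_{s_i}$. We extend forms to $M^P$ by summation and set
$$Y_P(M):=\{m\in M^P:q(m)>0\text{ for all }q\in\mathcal Q\}.$$
We write $Y_\bullet(M)$ for the disjoint union of these sets. A *scalar matrix* between two lists is a complex matrix whose non-zero entries connect equal sorts. A *partial unitary* of type $(P,Q)$, with $P$ and $Q$ non-empty, is an injective linear map $u\colon N\to M^Q$ on a subspace $N\subseteq M^P$ such that $q(un)=q(n)$ for all $q\in\mathcal Q$. Its inverse is again a partial unitary.

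Given $x\in M^P\setminus N$, form $M'$ by adjoining to $M$ a tuple $z$ of new basis vectors with sorts $Q$, and put $ux:=z$. Let $\mathcal F$ be the set of all forms on $M'$ that restrict to an element of $\mathcal Q$. Let $\mathcal Q'\subseteq\mathcal F$ consist of those for which $u$ is isometric on $N+\mathbb Cx$.

This is an enlargement. Indeed, given $q\in\mathcal Q$, decompose $x$ in the associated Hilbert space into a vector in the closure of $N$ and an orthogonal vector. Represent $z$ by the image of the first under $u$, plus a vector of the same length as the second in a new direction of one of the sorts in $Q$.

Each $m\in(M')^R$ is uniquely of the form $m_0+\Lambda z$, with $m_0\in M^R$ and $\Lambda$ a scalar matrix. Put $\mathcal F(m):=\{q\in\mathcal F:q(m)=0\}$ and
$$\Delta_q(\tilde x):=q(\tilde x)-q(u\tilde x)\qquad(q\in\mathcal F,\ \tilde x\in x+N).$$
This is a real affine function of $\tilde x$. We call $\tilde x$ *negative* for $m$ if $\Delta_q(\tilde x)<0$ for all $q\in\mathcal F(m)$. We call it *positive* if $\Lambda$ is injective and $\Delta_q(\tilde x)>0$ for all $q\in\mathcal F(m)$. The vectors of either kind form a convex set.

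**Lemma 5.1.** *Let $m\in Y_R(M')$.*

i) *There is a negative or a positive vector for $m$. Any such vector keeps its property under small perturbations of $m$ within a finite-dimensional subspace.*

ii) *If $\tilde x$ is negative, then $m^-:=m-\Lambda u\tilde x$ lies in $Y_R(M)$, and the segment from $m$ to $m^-$ lies in $Y_R(M')$.*

iii) *If $\tilde x$ is positive, complete $\Lambda$ to an invertible scalar matrix $g$ and write $m=g(m_1+u\tilde x,m_2)$, where $m_1,m_2$ have entries in $M$. Then $m^+:=(\tilde x,m_2)$ lies in $Y_\bullet(M)$, and the segment from $m$ to $g(u\tilde x,m_2)$ lies in $Y_R(M')$.*

**Proof.** i) If $\mathcal F(m)$ is empty, every $\tilde x$ is negative. Otherwise assign to $q\in\mathcal F(m)$ the real linear functional
$$(\lambda,n)\mapsto\lambda\big(q(x)-q(z)\big)+2\operatorname{Re}\big(q(x,n)-q(z,un)\big)\tag{3}$$
on $\mathbb R\oplus N$. These functionals form a convex set. It does not contain $0$, because $\mathcal F(m)\cap\mathcal Q'=\emptyset$. It is closed under pointwise convergence, because a bound on $q(z)$ confines $q$ to a compact set.

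By the Hahn–Banach Theorem there are $(\lambda,n)$ and $\varepsilon>0$ such that (3) is at least $\varepsilon$ on $\mathcal F(m)$. Decreasing $\lambda$ by $\eta>0$ decreases (3) by at most $\eta\|x\|^2$, so we may assume $\lambda\ne0$. Then (3) equals $\lambda\Delta_q(\tilde x)$ with $\tilde x=x+n/\lambda$. If $\lambda<0$, this vector is negative.

Let $\lambda>0$ and suppose that $\Lambda\kappa=0$ for some $\kappa\neq0$, which we may take to be supported on one sort. The form $q_\kappa(m'+\sum_j\mu_jz_j):=|\sum_j\mu_j\kappa_j|^2$, $m'\in M$, vanishes on $M$ and on $m$. Adding a large multiple of it to some $q\in\mathcal F(m)$ makes $\Delta_q(\tilde x)$ negative, a contradiction. So $\Lambda$ is injective and $\tilde x$ is positive.

A vector $\tilde x$ is negative precisely if $q(m)>0$ on the compact set $\{q\in\mathcal F:\Delta_q(\tilde x)\ge0\}$. This condition is open in $m$. If $\Lambda$ is injective, then $q(z)$ is uniformly bounded for $q\in\mathcal F(m')$ and $m'$ near $m$. So the same compactness argument applies to positive vectors.

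ii) For $\tau\in[0,1]$, let $\pi_\tau$ be the endomorphism of $M'$ which fixes $M$ and multiplies the entries of $u\tilde x$ by $\tau$. If some $q\in\mathcal Q'$ vanished on $\pi_\tau m$, then $q\circ\pi_\tau$ would lie in $\mathcal F(m)$. This would give $q(\tilde x)<\tau^2q(u\tilde x)=\tau^2q(\tilde x)$, which is impossible.

iii) Let $q\in\mathcal Q$ vanish on $m_2$. Compose it with the projection $M'\to M$ that sends $u\tilde x$ to $-m_1$. This gives an extension of $q$ in $\mathcal F(m)$, and hence $q(\tilde x)>q(m_1)$. Therefore $(\tilde x,m_2)\in Y_\bullet(M)$ and $(\tau m_1+u\tilde x,m_2)\in Y_\bullet(M')$ for all $\tau\in[0,1]$. ∎

We recall the setting of [AG11]. A *finitely separated graph* is a directed graph $E=(E^0,E^1,s,r)$ with a partition $\mathcal C$ of $E^1$ into finite non-empty sets $X$, each consisting of edges with a common source $s(X)$. The algebra $A=C^*(E,\mathcal C)$ is universally generated by mutually orthogonal projections $v\in E^0$ and elements $e=s(e)\,e\,r(e)$, $e\in E^1$, subject to
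$$e^*e'=\delta_{e,e'}\,r(e)\quad(e,e'\in X),\qquad\sum_{e\in X}ee^*=s(X)\qquad(X\in\mathcal C).$$
Thus each row $u_X=(e)_{e\in X}$ is a unitary from $\bigoplus_{e\in X}r(e)$ to $s(X)$. Let $\mathcal A$ be the \*-algebra with the same presentation. The commutative monoid $\mathcal M(E,\mathcal C)$ has generators $E^0$ and relations $s(X)=\sum_{e\in X}r(e)$. It maps to the monoid $V(A)$ of Murray–von Neumann classes of projections in matrices over $A$.

**Remark 5.2.** Take the vertices as sorts and fix a non-empty list $P_0$. Let $M_0$ have as a basis a tuple $\xi$ with sorts $P_0$, and equip it with all forms satisfying $q(\xi)=1$. Regard each $u_X$ as a partial unitary with domain $0$. Extend the $u_X$ and their inverses one vector at a time, in countably many transfinite rounds as in Proposition 2.2. This yields an enlargement $M_\infty$ on which all of them are everywhere defined.

Then $M_\infty$ is an $\mathcal A$-module, and each of its forms defines a \*-representation of $A$ in which $\xi$ has length one. Let $a$ be a matrix over $\mathcal A$ from $P_0$ to a list $R$. If $a$ is left invertible over $A$, it follows that $a\xi\in Y_R(M_\infty)$.

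**Theorem 5.3.** *The natural map $\mathcal M(E,\mathcal C)\to V(C^*(E,\mathcal C))$ is an isomorphism. Every conical commutative monoid, that is, one in which $x+y=0$ implies $x=y=0$, is isomorphic to $V(A)$ for a C\*-algebra $A$.*

**Proof.** We identify lists with diagonal projections. In the construction of $M_\infty$, define inductively a graded linear map $f$ into the rows over $A$ with source $P_0$. It sends $\xi$ to the identity matrix of $P_0$, and each new tuple $z=u_X^{\pm1}x$ to $u_X^{\pm1}f(x)$. On $M_\infty$ this map is $\mathcal A$-linear. By induction, each state $\varphi$ of the endomorphism algebra of $P_0$ gives one of the forms of $M_\infty$, namely $m\mapsto\varphi(f(m)^*f(m))$. Hence $a=f(y)$ is left invertible for every $y\in Y_R(M_\infty)$. Its cokernel is the projection $R-a(a^*a)^{-1}a^*$.

Call $y$ *standard* if this cokernel is equivalent to a list $P'$ with $[R]=[P_0]+[P']$ in $\mathcal M(E,\mathcal C)$. This property is constant along segments in $Y_\bullet(M_\infty)$. It is preserved by invertible scalar matrices and by the moves $(n,m)\mapsto(u_X^{\pm1}n,m)$. The elements of $Y_\bullet(M_0)$ are the $\Lambda\xi$ with $\Lambda$ an injective scalar matrix, and these are standard. By Lemma 5.1 and transfinite induction, every $y$ is standard.

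Approximating by matrices over $\mathcal A$ and using Remark 5.2, we conclude the following. Every left invertible matrix over $A$ from $P_0$ to $R$ has cokernel equivalent to a list $P'$ with $[R]=[P_0]+[P']$ in $\mathcal M(E,\mathcal C)$. For empty $P_0$ this is trivial.

If $P_0$ and $R$ are equivalent in $V(A)$, apply this to a unitary between them. All vertices are non-zero in $A$, as one sees by representing each of them on a copy of $\ell^2$. So $P'$ is empty, which proves injectivity.

By [AG11, Thm. 5.2], the vertices generate $K_0(A)$. Finite sums of vertices form an approximate unit. Hence $K_0(A)$ is the Grothendieck group of $V(A)$, and each projection is equivalent to a subprojection of a list. For every projection $p$ we therefore have $p\oplus P_0\sim R$ for suitable lists. So $p$ is equivalent to the cokernel of an isometry from $P_0$ to $R$, and thus to a list. This proves surjectivity.

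Given a conical monoid, take its non-zero elements as vertices. For each pair $(v,v')$ of vertices, let $\mathcal C$ contain a set of two edges leading from $v+v'$ to $v$ and to $v'$. Then $\mathcal M(E,\mathcal C)$ is the given monoid. ∎

A unital C\*-algebra $A$ is *properly infinite* if it contains two isometries with orthogonal ranges. It is *$K_1$-injective* if $\pi_0(U(A))\to K_1(A)$ is injective.

**Theorem 5.4.** *Let $A=\mathcal O_2*C(S^1)$ be universally generated by a unitary $w$ and isometries $e_1,e_2$ with $e_1e_1^*+e_2e_2^*=1$. The unitaries*
$$w\qquad\text{and}\qquad w':=e_1we_1^*+e_2e_2^*$$
*have the same class in $K_1(A)$ but lie in different components of $U(A)$. Thus $A$ is properly infinite and not $K_1$-injective.*

**Proof.** The unitary row $(e_1,e_2)$ conjugates $w\oplus1$ to $w'$, so the $K_1$-classes agree. The algebra belongs to the graph with one vertex and $\mathcal C=\{\{e_1,e_2\},\{w\}\}$. We use Remark 5.2 with $P_0$ of length one. Put $\epsilon(w^{\pm1}):=\pm1$, and put $\epsilon:=0$ on $(e_1,e_2)$ and its inverse.

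We construct compatible functions $\nu\colon Y_\bullet(M)\to\mathbb Z$ on all stages. They are to be constant along segments and to satisfy
$$\nu(vn)=\nu(n)+\epsilon(v),\qquad\nu(vn,m)=\nu(n,m)\quad\text{for non-empty tuples }m.\tag{4}$$
Here $v$ is any of the four partial unitaries, $n$ lies in its domain, and the arguments are assumed to lie in $Y_\bullet(M)$. Condition (4) for $v$ is equivalent to (4) for $v^{-1}$. Since $GL_k(\mathbb C)$ is polygonally connected, $\nu$ is automatically invariant under invertible scalar matrices.

On $M_0$ we take $\nu=0$, and at limits we take unions. Suppose that $\nu$ is given on $M$ and that $M'$ is obtained by extending $u$. In the notation of Lemma 5.1, put
$$\nu'(m):=\begin{cases}\nu(m^-)&\text{if }\tilde x\text{ is negative},\\ \nu(m^+)&\text{if }\tilde x\text{ is positive and }m_2\text{ is non-empty},\\ \nu(m^+)+\epsilon(u)&\text{if }\tilde x\text{ is positive and }m_2\text{ is empty}.\end{cases}$$

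*This is well defined.* For a fixed sign, the value is independent of $\tilde x$ by convexity. A different choice of $g$ changes $m_2$ by an invertible scalar matrix. It remains to compare a positive vector $x_+$ with a negative vector $x_-$. We may assume $g=1$, so that $m=(m_1+ux_+,m_2)$. Put $n:=x_+-x_-\in N$. Since $\Delta_q$ is affine, $x_++\tau n$ is positive and $x_--\tau n$ is negative for all $\tau\ge0$. Lemma 5.1 gives
$$(x_++\tau n,\ m_2)\in Y_\bullet(M),\qquad(m_1+(1+\tau)un,\ m_2)\in Y_\bullet(M).$$
Moreover, $(n,m_2)\in Y_\bullet(M)$. Indeed, a form vanishing on it would extend to some $q\in\mathcal F(m)$ as in the proof of Lemma 5.1 iii), and then $\Delta_q(x_+)=\Delta_q(x_-)$, which is absurd. After rescaling the first blocks, we obtain segments in $Y_\bullet(M)$ from $m^+$ to $(n,m_2)$ and from $m^-$ to $(un,m_2)$. By (4), the two values of $\nu'(m)$ agree.

The function $\nu'$ extends $\nu$, since $m^-=m$ for $m\in Y_\bullet(M)$. By Lemma 5.1 i) it is locally constant, hence constant, along segments.

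*It satisfies (4).* First let $n$ and $vn$ both have entries in $M$. The tuples $(n,m)$ and $(vn,m)$ then have the same positive and the same negative vectors, and the associated tuples in $Y_\bullet(M)$ differ by replacing $n$ with $vn$. In the negative case the assertion is (4) for $\nu$. In the positive case $m$ is non-empty and no term $\epsilon(u)$ occurs. The values are then $\nu(\tilde x,n,m_2)$ and $\nu(\tilde x,vn,m_2)$, which agree by (4).

Up to inversion and scaling, the only other case is $v=u$ and $n\in x+N$. Write $m=m_0+\Lambda un$, where $m_0$ has entries in $M$. Each $q\in\mathcal Q'$ satisfies $q(n)=q(un)$, so we can scale $\Lambda$ to zero in both $(n,m)$ and $(un,m)$ without leaving $Y_\bullet(M')$. Now $(n,m_0)\in Y_\bullet(M)$, and $n$ is positive for $(un,m_0)$. Thus (4) holds by the definition of $\nu'$.

On $M_\infty$ we obtain $\nu(w\xi)=1$, whereas
$$\nu(w'\xi)=\nu(we_1^*\xi,\ e_2^*\xi)=\nu(e_1^*\xi,\ e_2^*\xi)=\nu(\xi)=0.$$
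A path from $w$ to $w'$ in $A^\times$ could be replaced by a polygonal one with vertices in $\mathcal A$. By Remark 5.2 it would give a polygonal path from $w\xi$ to $w'\xi$ in $Y_\bullet(M_\infty)$. This is impossible. ∎

## 6. Prospects

We close with two questions that the method leaves open.

**Remark 6.1 (Other targets).** Theorem 3.3 uses that the classifying space of the target is an open orbit in a module. We do not know whether every map $X\to\mathbf BG$ is induced by a homomorphism of Banach–Lie groups when $G$ is an arbitrary Banach–Lie group. For the compact groups $F_4,E_6,E_7,E_8$, Corollary 3.4 gives Banach–Lie groups equivalent to their string groups as loop spaces, but it gives no homomorphism onto $G$.

**Problem:** Does $E_8$ have a 3-connected cover which is an extension of Banach–Lie groups?

**Remark 6.2 (Geometry of the covers).** The groups of Theorem 4.1 come from a free construction with many choices. For geometric applications one would like a small and explicit Banach–Lie algebra for $\operatorname{String}(n)$, together with a smooth comparison with the models of [BCSS07] and [NSW13].

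## Appendix A. Open sets, convexity and contractions

The first lemma is a variant of standard facts from [Pal66].

**Lemma A.1.** *Let $U$ be an open subset of a seminormed space $E$.*

i) *If $(E_\alpha)$ is a directed family of subspaces with dense union, then $\operatorname{colim}_\alpha\pi_k(U\cap E_\alpha)\to\pi_k(U)$ is bijective for all $k\geq 0$ and all base points in the union.*

ii) *Let $p\colon E\to E'$ be a continuous linear surjection onto a seminormed space. If $p(U)$ is open and the fibres of $p|_U$ are convex, then $U\to p(U)$ is a weak equivalence.*

**Proof.** A compact subset of $U$ has positive distance from the complement. So a map from a finite simplicial complex into $U$ is linearly homotopic to its affine interpolation on a fine subdivision, and the values at the vertices may be moved slightly. Applied to spheres and discs, this proves i).

For ii), let $\alpha\colon S^{k-1}\to U$ be given, together with an extension $\beta\colon D^k\to p(U)$ of $p\alpha$. We may assume that both are piecewise affine. Choose a linear section $s$ of $p$. If $u_0\in U$ lies over $\beta(z_0)$, then $z\mapsto u_0+s(\beta(z)-\beta(z_0))$ is a piecewise affine lift of $\beta$, with values in $U$ near $z_0$. As the fibres are convex, a partition of unity combines these lifts into a lift $D^k\to U$. Its boundary values are fibrewise linearly homotopic to $\alpha$. Hence all relative homotopy sets are trivial. ∎

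**Lemma A.2.** *Let $\mathcal Q$ be compact and convex and let $T$ be convex. Let $F\colon\mathcal Q\times T\to\mathbb R$ be continuous and affine in the first variable and concave in the second. If for each $q$ there is a $t$ with $F(q,t)>0$, then one $t$ works for all $q$.*

**Proof.** By compactness, finitely many points $t_1,\dots,t_r$ suffice. The compact convex set $\{(F(q,t_i))_i:q\in\mathcal Q\}$ misses the closed negative orthant. Separation gives convex weights $\lambda_i$ with $\sum_i\lambda_iF(q,t_i)>0$ for all $q$. Take $t=\sum_i\lambda_it_i$. ∎

**Theorem A.3** (Parrott [Par78]). *Let $\mathcal H_1,\mathcal H_2$ be subspaces of a real or complex Hilbert space $\mathcal H$. Let $T_0\colon\mathcal H_1\to\mathcal H$ and $S_0\colon\mathcal H_2\to\mathcal H$ be contractions with $\langle T_0x,y\rangle=\langle x,S_0y\rangle$. Then there is a contraction $T$ on $\mathcal H$ with $T|_{\mathcal H_1}=T_0$ and $T^*|_{\mathcal H_2}=S_0$.*

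After passing to closures, this is the contractive completion of a $2\times2$ operator matrix with prescribed contractive first row and first column.
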